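\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\db}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathscr D}
\newcommand{\PP}{\mathscr P}
\newcommand{\ee}{\mathsf e}
\newcommand{\ii}{\mathsf i}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The $\db$-Neumann problem on $C^{1,1}$ domains]
{Sharp H\"older estimates for the $\db$-Neumann problem on
strictly pseudoconvex domains with $C^{1,1}$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
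We prove the Lieb--Range estimates for the $\db$-Neumann problem, with
the optimal gain of half a derivative, on strictly pseudoconvex domains
whose boundary is only $C^{1,1}$. They hold in every degree and for every
Hermitian metric. On these domains the Bergman projection is bounded on
$L^p$, $1<p<\infty$, and on $C^\beta$, $0<\beta<1$. The corresponding
$C^k$ estimates hold for $C^{k+1,1}$ boundaries and, with weights, on
Henkin--Leiterer domains with arbitrary critical sets. The proof replaces
integral kernels by a scaling argument and a Liouville theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n\ge2$ with a smooth Hermitian
metric. Let $D=\{r<0\}\subset\subset X$, where $r$ is defined near
$\overline D$ and is strictly plurisubharmonic near $\partial D$. The
gradient of $r$ is allowed to vanish on $\partial D$, as in the work of
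Henkin and Leiterer \cite{HL}. Put $\gamma=|\partial r|$.

The basic question is how regular a $(0,q)$-form $f$ satisfying the
$\db$-Neumann boundary condition must be, given the regularity of $\db f$
and $\db^*f$. For smooth boundaries it was answered by Greiner and Stein
\cite{GS} and by Lieb and Range \cite{LR1,LR2} for a Levi metric, and by
Beals, Greiner and Stanton \cite{BGS} for a general metric. Ehsani carried
the method of Lieb and Range over to domains with isolated singular
boundary points.

\begin{thrm}[\cite{Eh}]\label{old}
Suppose that $r$ is a smooth Morse function and the metric is a Levi
metric. Let $q\ge1$, $\alpha<1/4$ and $N>3(n+6)+8k$. For
$f\in L^2_{0,q}(D)\cap\Dom(\db)\cap\Dom(\db^*)$,
\[
\|\gamma^Nf\|_{C^{k+\alpha}}\lesssim
\sum_{j\le k}\bigl(\|\gamma^{j+2}\nabla^j\db f\|_\infty
+\|\gamma^{j+2}\nabla^j\db^*f\|_\infty\bigr)+\|f\|_2 .
\]
\end{thrm}

All of these results need a smooth defining function. We show that bounded
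second derivatives suffice. As usual, $C^{k+1,1}$ is the class of
functions with Lipschitz derivatives of order $k+1$. Strict
plurisubharmonicity means that the complex Hessian has a positive lower
bound almost everywhere. Our main theorem is

\begin{thrm}\label{main}
Let $k\ge0$, $r\in C^{k+1,1}$, $q\ge1$, and
$f\in L^2_{0,q}(D)\cap\Dom(\db)\cap\Dom(\db^*)$.
\begin{enumerate}
\item[i)] If $dr\ne0$ on $\partial D$, then
\[
\|f\|_{C^{k+1/2}}\lesssim\|\db f\|_{C^k}+\|\db^*f\|_{C^k}+\|f\|_2 ,
\]
where for $k=0$ the data need only be bounded.
\item[ii)] With no hypothesis on the critical points of $r$,
\[
\|\gamma^{n+k+1/2}f\|_{C^{k+1/2}}\lesssim
\sum_{j\le k}\bigl(\|\gamma^{n+1+j}\nabla^j\db f\|_\infty
+\|\gamma^{n+1+j}\nabla^j\db^*f\|_\infty\bigr)+\|f\|_2 .
\]
\end{enumerate}
\end{thrm}

Part ii) contains Theorem \ref{old}. The theorem is deduced from two
results on the operators of the $\db$-Neumann problem. In both,
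$D\subset\subset\C^n$ is strictly pseudoconvex with $dr\neq0$ on
$\partial D$, and carries any Hermitian metric smooth on $\overline D$. We
write $N_q$ for the $\db$-Neumann operator, $P$ for the Bergman
projection, and $K$ for its kernel.

\begin{thrm}\label{neumann}
If $\partial D$ is $C^{1,1}$, then the operators $\db^*N_q$ and $\db N_q$,
$q\ge1$, and $N_1\db$ are bounded from $L^\infty(D)$ to
$C^{1/2}(\overline D)$. They are bounded on $L^p(D)$ for $1\le p\le\infty$.
\end{thrm}

\begin{thrm}\label{bergman}
If $\partial D$ is $C^{1,1}$, then $P$, and even the operator with kernel
$|K|$, is bounded on $L^p(D)$ for $1<p<\infty$. If $\partial D$ is
$C^{k+1,1}$, then $P$ is bounded on $C^\beta(\overline D)$ for every
non-integer $\beta\in(0,k+1)$.
\end{thrm}

The gain of $1/2$ cannot be improved even on the ball \cite{Ke}. We do not
claim that the power of $\gamma$ in Theorem \ref{main} is the smallest
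possible.

To our knowledge, Theorem \ref{main} i) and Theorem \ref{neumann} are new
already for $C^2$ boundaries. On rough domains the $\db$-Neumann operator
has been studied in $L^2$-Sobolev spaces, see for instance \cite{MS}. The
sharp H\"older estimates of Gong \cite{Go} and of Shi and Yao \cite{SY} on
$C^2$ domains concern solutions other than the canonical one. For the
Bergman projection, Lanzani and Stein \cite{LS} proved the $L^p$ bounds for
$C^2$ boundaries, and Ehsani and Lieb \cite{EL} proved weighted bounds at
Morse singularities. In H\"older spaces Shi \cite{Sh}, improving on Ligocka
\cite{Li}, showed that $P$ maps $C^{k+\beta}$ to
$C^{k+\min(\alpha,\beta/2)}$ if $\partial D$ is $C^{k+3+\alpha}$. Theorem
\ref{bergman} needs less boundary regularity and has no loss.

The difficulty with a $C^{1,1}$ boundary is that the Levi form may
oscillate by a fixed amount at every scale. There is no Levi polynomial
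from which to build a kernel, and rescaling the domain does not lead to
the Heisenberg group. It leads to a domain $\{\re W>\psi(Z)\}$, where
$\psi$ can be any strictly plurisubharmonic function with bounded second
derivatives. Such a domain is still invariant under translations in
$\im W$. We show that this one symmetry is enough for a Liouville theorem,
and we obtain the estimates from it by contradiction.

This way of proving H\"older estimates is due, for elliptic equations, to
Simon \cite{Si}. The reduction of a translation invariant model to
weighted $\db$-problems is familiar from \cite{NRSW,Chr}. Our passage to a
single frequency follows the idea of Beurling's theorem on the spectrum of
a bounded function, and the integration by parts \eqref{bell} is Bell's
\cite{Be}.

Section \ref{adm} describes the domains and their scaling limits. The
Liouville theorem is proved in Section \ref{liou}. Section \ref{est}
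contains the proofs of Theorems \ref{neumann} and \ref{bergman}. In Section
\ref{ck} we prove Theorem \ref{main} and apply it to the canonical
solution.

\section{Admissible domains}\label{adm}

\begin{defn}
Let $k\ge0$ and $A\ge1$. A domain $D\subset\C^n$, with a smooth Hermitian
metric on $\C^n$, is \emph{admissible of order $k$} if
$D=\{z\in V:r(z)<0\}$ for an open set $V\subset B(0,A)$, where
\begin{enumerate}
\item[i)] $\{r\le1/A\}$ has distance at least $1/A$ from $\partial V$;
\item[ii)] the derivatives of $r$ of order $\le k+2$ are bounded by $A$,
the complex Hessian of $r$ is at least $1/A$ on $V$, and
$|\nabla r|\ge1/A$ on $\partial D$;
\item[iii)] the inverse of the metric, and the derivatives of the metric
of order $\le k+4$, are bounded by $A$.
\end{enumerate}
We call $D$ \emph{smooth} if moreover $r\in C^\infty$.
\end{defn}

Constants in $\lesssim$ depend only on $n$, $k$, $A$ and the exponents
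involved. The domains of Theorems \ref{neumann} and \ref{bergman} are
admissible. Mollifying $r$ and adding small positive constants, we exhaust
any admissible domain from inside by smooth admissible domains $D_j$, with
a constant $A$ independent of $j$. We write
$\delta(z)=\operatorname{dist}(z,\partial D)$, so that $\delta\simeq|r|$
in $D$.

Let $\DD=\db+\db^*$ act on sums $u=u_0+\dots+u_n$ of $(0,q)$-forms. It is
self-adjoint. By H\"ormander's theorem \cite{Ho} its kernel is the Bergman
space $A^2(D)$, and $\|u\|_2\lesssim\|\DD u\|_2$ if $u_0\perp A^2(D)$.
Define $u=Sv$ by
\begin{equation}\label{defS}
u\in\Dom(\DD),\qquad \DD u=v-Pv_0,\qquad u_0\perp A^2(D).
\end{equation}
The operator $S$ is bounded and self-adjoint on $L^2$. It equals
$\db^*N_q+\db N_q$ in degree $q\ge1$, and $N_1\db$ in degree $0$. If $D$
is smooth, then $S$ and $P$ preserve $C^\infty(\overline D)$ by Kohn's
theorem \cite{FK}.

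Near a boundary point choose an orthonormal frame $L_1,\dots,L_n$ of
$(1,0)$-fields with $L_jr=0$ for $j<n$. Its coefficients are bounded in
$C^{k,1}$. Let $\omega^j$ be the dual frame, $\ee_j=\bar\omega^j\wedge$,
and $\ii_j=\ee_j^*$. Write $u=u'+\ee_nu''$, where $u'$ and $u''$ do not
contain $\bar\omega^n$. The boundary condition is $u''=0$ on $\partial D$.
With vector fields acting on the coefficients in this frame,
\begin{equation}\label{frame}
\DD u=\DD_bu'-L_nu''+\ee_n(\bar L_nu'-\DD_bu'')+O(|u|),\qquad
\DD_b=\sum_{j<n}(\ee_j\bar L_j-\ii_jL_j).
\end{equation}

The field $L=L_n/(L_nr)$ does not depend on the frame. Let $L^t$ be its
transpose, and let $\chi_0$ be a cutoff supported in a collar of
$\partial D$ and equal to $1$ in a smaller collar. If $\Theta$ is
holomorphic near $\overline D$, then $L\overline\Theta=0$. Since $Lr=1$,
integration by parts gives
\begin{equation}\label{bell}
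(v,\Theta)=(B_mv,\Theta),\qquad
B_mv=\frac{r^m}{m!}(L^t)^m(\chi_0v)+(1-\chi_0)v .
\end{equation}
For $m\le k+1$ the coefficients of $(L^t)^m$ are bounded.

We now describe the models. Fix $\Lambda\ge1$, and let $\PP$ be the set of
real $\psi\in C^{1,1}(\C^{n-1})$ with $\psi(0)=0$, $d\psi(0)=0$,
$|\nabla^2\psi|\le\Lambda$, and complex Hessian at least $1/\Lambda$. This
set is compact in $C^1_{loc}$. Put
\[
\rho=\re W-\psi(Z),\qquad U_\psi=\{(Z,W):\rho>0\}.
\]
On forms in $d\bar Z_1,\dots,d\bar Z_{n-1}$ define
\[
\DD_\psi=\sum_{j<n}\bigl(\ee_j\partial_{\bar Z_j}
-\ii_j(\partial_{Z_j}+2\psi_j\partial_W)\bigr),\qquad
\psi_j=\partial\psi/\partial Z_j .
\]
The same formula with $\psi=0$ defines an elliptic operator $\DD_0$ on
$\C^{n-1}$ with constant coefficients.

\begin{defn}
A \emph{test function} for $\psi$ is an entire function
\[
\Theta(Z,W)=g(Z)\,e^{-\tau W}\widehat\chi(W+\ell(Z)),\qquad
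\widehat\chi(W)=\int\chi(\sigma)e^{-\sigma W}d\sigma .
\]
Here $\tau>0$, $\ell$ is complex affine, and for some
$0<c\le\tau/(2\Lambda)$ we require that
$\chi\in C_c^\infty\bigl(-\frac c{4\Lambda},\frac c{4\Lambda}\bigr)$ and
that $g$ is entire with
\[
\int|g|^2e^{-2\tau\psi+2c|Z|^2}<\infty .
\]
\end{defn}

The weight $2\tau\psi-2c|Z|^2$ has complex Hessian at least
$\tau/\Lambda$. It also has bounded second derivatives, so on each unit
ball it differs from the real part of a complex affine function by $O(1)$.
The mean value inequality therefore gives $|g|\le Ce^{\tau\psi-c|Z|^2}$.
Moreover $|\widehat\chi(W)|\le C_N(1+|W|)^{-N}e^{c|\re W|/4\Lambda}$ and
$|\psi|\le\Lambda|Z|^2$. Hence, for every $N$,
\begin{equation}\label{decay}
|\Theta|\le C_N(1+|Z|+|W|)^{-N}\qquad\text{on }\{\rho\ge-2\}.
\end{equation}

\begin{lemma}\label{stab}
Let $\psi_\nu$ satisfy the conditions defining $\PP$ on balls
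$B(0,R_\nu)$, where $R_\nu\to\infty$ and $R_\nu=\infty$ is allowed.
Suppose $\psi_\nu\to\psi$ locally uniformly, and let $g,\tau,c$ be as
above. Then there are holomorphic functions $g_\nu$ on $B(0,R_\nu)$,
converging to $g$ locally uniformly, such that
$\int|g_\nu|^2e^{-2\tau\psi_\nu+2c|Z|^2}$ is bounded.
\end{lemma}

\begin{proof}
Choose $s_\nu\to\infty$ so slowly that $2s_\nu<R_\nu$ and
$|\psi_\nu-\psi|\le1$ on $B(0,2s_\nu)$. Let $\eta_\nu$ be a cutoff
supported in that ball, equal to $1$ on $B(0,s_\nu)$, with gradient
$O(1/s_\nu)$. By H\"ormander's theorem we can solve
$\db e_\nu=g\,\db\eta_\nu$ with
$\int|e_\nu|^2e^{-2\tau\psi_\nu+2c|Z|^2}=O(s_\nu^{-2})$. Take
$g_\nu=\eta_\nu g-e_\nu$.
\end{proof}

The models arise as follows. Let $D_\nu$ be smooth admissible domains with
a fixed $A$, and let $z_\nu\in D_\nu$ with $t=t_\nu=\delta(z_\nu)\to0$. Let
$p_\nu$ be the boundary point nearest to $z_\nu$. Choose affine coordinates
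$(z',w)$ centred at $p_\nu$, and a frame with $L_j(p_\nu)=\partial_{z_j}$
and $L_n(p_\nu)=\partial_w$, so that in a ball of fixed size
\[
D_\nu=\{\re w>\varphi(z',\im w)\},\qquad \varphi(0)=0,\quad
d\varphi(0)=0,\quad|\nabla^2\varphi|\lesssim1 .
\]
The Levi form of the boundary differs from the complex Hessian of
$\varphi(\cdot,0)$ by $O(|z'|)$. So the latter has a uniform positive
lower bound near $0$. Put
\[
z'=\sqrt t\,Z,\qquad w=tW,\qquad \psi_\nu(Z)=t^{-1}\varphi(\sqrt t\,Z,0).
\]
For a $\Lambda$ depending only on $n$ and $A$, a subsequence of $\psi_\nu$
converges in $C^1_{loc}$ to some $\psi\in\PP$. Moreover
\begin{equation}\label{rigid}
|t^{-1}\varphi(\sqrt t\,Z,t\im W)-\psi_\nu(Z)|\lesssim
\sqrt t\,|Z||W|+t|W|^2 .
\end{equation}
Thus the rescaled domains converge to $U_\psi$, and the points $z_\nu$
stay in a compact subset of $U_\psi$. The frame is uniformly Lipschitz,
and the coefficient of $\partial_w$ in $L_j$ is determined by $L_jr=0$.
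It follows that, uniformly on compact subsets of $U_\psi$,
\begin{equation}\label{fields}
\begin{gathered}
L_j=\partial_{z_j}+O(\sqrt t)\nabla_{z'}+\sqrt t\,(2\psi_j+o(1))\partial_w
\qquad(j<n),\\
L_n=\partial_w+O(\sqrt t)\nabla,\qquad
r/L_nr=t\,(2\rho+o(1)),\qquad \delta/t\simeq\rho .
\end{gathered}
\end{equation}
We call this construction \emph{scaling at $z_\nu$}. We pass to
subsequences without comment, and usually drop the index $\nu$.

\begin{lemma}\label{transplant}
For every test function $\Theta$ for $\psi$ there are functions
$\Theta_\nu$, holomorphic near $\overline{D}_\nu$, which converge to
$\Theta$ locally uniformly on $U_\psi$ and satisfy
\[
|\Theta_\nu|\le C_N(1+|Z|+|W|)^{-N}\quad\text{on }D_\nu,\text{ for every }N.
\]
\end{lemma}

\begin{proof}
Let $R=t^{-1/16}$. Apply Lemma \ref{stab} on $B(0,2R)$, and let
$\Theta_\nu'$ be $\Theta$ with $g$ replaced by $g_\nu$. Let $\Xi$ be a
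standard cutoff supported in $\{|Z|\le R,\ |W|\le R^3\}$, equal to $1$
where $|Z|\le R/2$ and $|W|\le R^3/2$. On its support the right side of
\eqref{rigid} is $o(1)$.

For a small fixed $c_0>0$, we therefore have $\re W-\psi_\nu\ge-2$ on the
part of $D^+=\{r<c_0t\}$ that meets this support. So $\Xi\Theta_\nu'$
satisfies \eqref{decay} on $D^+$ uniformly in $\nu$, and
$\db(\Xi\Theta'_\nu)=O(t^N)$ for every $N$. The set $D^+$ is bounded and
pseudoconvex. H\"ormander's theorem gives $e_\nu$ on $D^+$ with
$\db e_\nu=\db(\Xi\Theta_\nu')$ and $\|e_\nu\|_2=O(t^N)$. Since $D^+$
contains a neighborhood of $D_\nu$ of width $\simeq t$, interior estimates
give $\sup_{D_\nu}|e_\nu|=O(t^N)$ for every $N$. Finally
$|Z|+|W|\lesssim1/t$ on $D_\nu$, so $\Theta_\nu=\Xi\Theta_\nu'-e_\nu$ has
the required properties.
\end{proof}

\section{A Liouville theorem}\label{liou}

\begin{thrm}\label{liouville}
Let $\psi\in\PP$, $m\ge0$ and $0<\lambda<m+1$. Let $G=G_0+\dots+G_{n-1}$
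be a sum of forms in $d\bar Z$ on $U_\psi$ such that
\[
|G|\le C\rho^{-\lambda},\qquad\partial_{\bar W}G=0,\qquad\DD_\psi G=0,
\]
in the sense of distributions, and
\begin{equation}\label{orth}
\int_{U_\psi}\rho^m\,G_0\,\overline\Theta=0\qquad
\text{for every test function }\Theta .
\end{equation}
Then $G=0$.
\end{thrm}

\begin{proof}
We have $\DD_0G=2\sum\psi_j\ii_j\partial_WG$. By Cauchy's estimates in $W$
and elliptic estimates in $Z$, locally bounded families of solutions are
bounded in $W^{1,p}_{loc}$ for all $p<\infty$. In particular they are
equicontinuous.

The hypotheses are invariant under recentring. By this we mean the change
of coordinates
\[
\tilde Z=Z-Z^0,\qquad
\tilde W=W-W^0-2\sum\psi_j(Z^0)\tilde Z_j,\qquad\re W^0=\psi(Z^0).
\]
It preserves $\rho$ and the two equations, and replaces $\psi$ by another
element of $\PP$. It also preserves the class of test functions. Indeed,
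the change of centre in the factor $e^{2c|Z|^2}$ is absorbed by decreasing
$c$ slightly, which is possible because $\chi$ has compact support.

\smallskip\noindent
\emph{Step 1. Reduction to one frequency.} Suppose $G\ne0$. For fixed $Z$,
the function $G(Z,\cdot)$ is bounded and holomorphic in each half-plane
$\{\rho>\rho_0>0\}$. Its Fourier transform along vertical lines, taken with
respect to the exponentials $e^{-i\tau\im W}$, is therefore supported in
$\tau\ge0$. If the support were contained in $\{0\}$ for all $Z$, then $G$
would be independent of $W$. It would then vanish, since $\lambda>0$. So
some $\tau>0$ lies in the support for some $Z$.

For small $\varepsilon$, convolve $G$ in $\im W$ with a Schwartz function
whose Fourier transform is supported in
$(\tau-\varepsilon,\tau+\varepsilon)$ and is nonzero at $\tau$. The result
$G^\varepsilon$ is not zero, and it satisfies all the hypotheses. Let
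$a_\varepsilon=\sup_{\rho=1}|G^\varepsilon|$. The function
$e^{\tau W}G^\varepsilon$ has exponential type at most $\varepsilon$ in
$W$, so Bernstein's inequalities give
\begin{equation}\label{bern}
|G^\varepsilon|+\varepsilon^{-1}|\partial_WG^\varepsilon+\tau G^\varepsilon|
\lesssim a_\varepsilon\, e^{-\tau(\rho-1)+\varepsilon|\rho-1|}.
\end{equation}

Recentre so that $|G^\varepsilon(0,1)|\ge a_\varepsilon/2$, divide by
$a_\varepsilon$, and let $\varepsilon\to0$ along a suitable sequence. The
recentred functions $\psi$ converge to an element of $\PP$, which we again
call $\psi$. The forms converge locally uniformly to $e^{-\tau W}H(Z)$,
where
\[
H(0)\ne0,\qquad|H|\le Ce^{\tau\psi},\qquad
\sum_j\bigl(\ee_j\partial_{\bar Z_j}
-\ii_j(\partial_{Z_j}-2\tau\psi_j)\bigr)H=0 .
\]
By Lemma \ref{stab}, \eqref{decay} and \eqref{bern}, condition
\eqref{orth} passes to the limit. Use it with the same $\tau$, with
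$\ell=0$ and with $\chi(0)\ne0$. Integrating first in $\im W$ and then in
$\rho$, we obtain
\begin{equation}\label{orth2}
\int H_0\,\bar g\,e^{-2\tau\psi}=0
\end{equation}
for every entire $g$ such that $\int|g|^2e^{-2\tau\psi+2c|Z|^2}<\infty$
for some $c>0$.

\smallskip\noindent
\emph{Step 2. The form $H$ vanishes.} In this step norms, inner products
and adjoints refer to the weight $e^{-2\tau\psi}$ on $\C^{n-1}$, and
constants may depend on $\tau$. The equation for $H$ is $(\db+\db^*)H=0$.
For compactly supported $F$, H\"ormander's inequality gives
\[
\|(\db+\db^*)F\|^2=\|\db F\|^2+\|\db^*F\|^2\ge
\|\db F_0\|^2+\frac{2\tau}\Lambda\|F-F_0\|^2 .
\]
Let $I(R)=\int_{|Z|<R}|H|^2e^{-2\tau\psi}$. Let $0\le\eta\le1$ be a cutoff
supported in $B(0,2R)$, equal to $1$ on $B(0,R)$, with gradient $O(1/R)$.
Taking $F=\eta H$ gives
\begin{equation}\label{cacc}
\|\db(\eta H_0)\|^2+\|\eta(H-H_0)\|^2\lesssim R^{-2}I(2R).
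\end{equation}

For large $R$ the weight $2\tau\psi-2|Z|^2/R^2$ has complex Hessian at
least $\tau/\Lambda$. We can therefore solve $\db y=\db(\eta H_0)$ with
$\|e^{|Z|^2/R^2}y\|^2\lesssim R^{-2}I(2R)$. The function $g=\eta H_0-y$ is
allowed in \eqref{orth2}. Hence
\[
(H_0,\eta H_0)=(H_0,y)\lesssim
R^{-1}I(2R)^{1/2}\,\|e^{-|Z|^2/R^2}H\| .
\]
Together with \eqref{cacc}, this yields
\[
I(R)\lesssim R^{-1}\sum_{j\ge1}e^{-4^{j-1}}I(2^jR).
\]
Thus a bound $I(R)=O(R^a)$ as $R\to\infty$ improves to $I(R)=O(R^{a-1})$.
It holds for $a=2n-2$, so it holds for $a=-1$. Since $I$ is nondecreasing,
$I=0$. This contradicts $H(0)\neq0$.
\end{proof}

\section{Estimates}\label{est}

We first prove estimates on smooth admissible domains, with constants that
do not depend on the higher derivatives of $r$. Put
$\|v\|_{(\beta)}=\|v\|_{C^\beta}$ for $\beta>0$, and
$\|v\|_{(\beta)}=\sup\delta^{-\beta}|v|$ for $\beta\le0$.

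\begin{prop}\label{Papriori}
Let $D$ be smooth and admissible of order $k$, and let $0\le m\le k+1$.
Suppose that $m-1<\beta<m$, or that $m=1$ and $\beta=0$. Then for
$v\in C^\infty(\overline D)$,
\[
\sup_D\delta^{m-\beta}|\nabla^mPv|\lesssim\|v\|_{(\beta)} .
\]
\end{prop}

\begin{proof}
The left side is finite by Kohn's theorem. If the estimate fails, there
are $D_\nu$, $v=v_\nu$ and $h=Pv$ such that the left side equals $1$ while
$\|v\|_{(\beta)}\to0$. Choose $z_\nu$ at which
$\delta^{m-\beta}|\nabla^mh|\ge1/2$.

We claim that $t=\delta(z_\nu)\to0$. If $\beta\ge0$, this follows from
$\|h\|_2\le\|v\|_2\to0$. We treat $\beta<0$ after the other cases. For
$\delta(z)\ge c$, the kernel $K(\cdot,z)$ is the projection of a bump
function of uniform size. By the case $\beta=1/2$ it is uniformly bounded.
So $|h(z)|\le C(c)\|v\|_{L^1}\to0$, and again $t\to0$.

Scale at $z_\nu$. For $|\alpha|=m$ the holomorphic functions
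$t^{m-\beta}\partial_z^\alpha h$ converge on $U_\psi$ to functions
$G^\alpha$ with $|G^\alpha|\lesssim\rho^{\beta-m}$. At least one of these
is nonzero. Suppose $\partial^\alpha=\partial_{z_j}\partial^{\alpha'}$ with
$j<n$. Then
\[
\partial_W\bigl(t^{m-\beta}\partial^\alpha h\bigr)=
\sqrt t\,\partial_{Z_j}\bigl(t^{m-\beta}\partial_w\partial^{\alpha'}h\bigr)
\to0 .
\]
So $G^\alpha$ is independent of $W$, and it vanishes because $\beta<m$.
Consequently $G=\lim t^{m-\beta}\partial_w^mh$ is not zero.

Integration along normals gives $|\nabla^jh|\lesssim\log(2+1/\delta)$ for
$j<m$. By \eqref{fields},
\begin{equation}\label{Bh}
|B_mh|\lesssim\delta^\beta\ \text{ on }D_\nu,\qquad
t^{-\beta}B_mh\to\frac{(-2\rho)^m}{m!}\,G\ \text{ locally uniformly on }U_\psi.
\end{equation}
If $\beta\le0$, let $v^\sharp=v$. If $\beta>0$, glue the Taylor
polynomials of $v$ of degree $m-1$ by a Whitney partition of unity. This
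gives $\tilde v$, smooth in $D$, with
\[
|v-\tilde v|\lesssim\|v\|_{(\beta)}\delta^\beta,\qquad
\sum_{j\le m}|\nabla^j\tilde v|\lesssim\|v\|_{(\beta)}\delta^{\beta-m}.
\]
Let $v^\sharp=B_m\tilde v+v-\tilde v$. In both cases
$|v^\sharp|\lesssim\|v\|_{(\beta)}\delta^\beta$.

For the functions $\Theta_\nu$ of Lemma \ref{transplant}, \eqref{bell}
gives
\[
(B_mh,\Theta_\nu)=(h,\Theta_\nu)=(v,\Theta_\nu)=(v^\sharp,\Theta_\nu).
\]
Divide by $t^{n+1+\beta}$ and pass to the variables $(Z,W)$. The
integrands on the two outer sides are bounded by
$C_N(\delta/t)^\beta(1+|Z|+|W|)^{-N}$. As $\beta>-1$, thin layers at the
boundary and the regions near infinity make uniformly small
contributions. The right side tends to $0$, so \eqref{Bh} shows that $G$
satisfies \eqref{orth}. Since $G$ is a holomorphic function,
$\DD_\psi G=0$. Theorem \ref{liouville} with $\lambda=m-\beta$ gives
$G=0$, a contradiction.
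\end{proof}

For forms, compactness of the rescaled solutions is no longer automatic.
It will come from the fact that the normal part solves a Dirichlet
problem. We use the following classical estimate \cite{Ca,Ac}. Let $D$ be
admissible, and let $a$ be a real symmetric, uniformly elliptic matrix
with Lipschitz entries. If $y\in H^1_0(D)$ and $\dv(a\nabla y)=\dv F$, then
\begin{equation}\label{bmo}
\|\nabla y\|_{L^2(D)}+\|\nabla y\|_{BMO(D)}\lesssim\|F\|_\infty .
\end{equation}
Here mean oscillations are taken over the sets $D\cap B$, where $B$ is a
Euclidean ball centred in $\overline D$. The constant depends only on the
bounds for $a$ and for $\partial D$.

\begin{prop}\label{Sapriori}
Let $D$ be smooth and admissible of order $0$. Then
$\|Sv\|_{C^{1/2}}\lesssim\|v\|_\infty$ for all $v$ smooth on $\overline D$.
\end{prop}

\begin{proof}
Let $u=Sv$ and $h=Pv_0$. Fix $p=8n$. Let $[F]_z$ be the $L^p$ mean of $F$
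over $B(z,\delta(z)/4)$, and put
\[
M=\sup_z\delta(z)^{1/2}[\nabla u]_z<\infty .
\]
Morrey's inequality and the usual Hardy--Littlewood chain argument give
$\|u\|_{C^{1/2}}\lesssim M+\|u\|_2$. It is therefore enough to bound $M$.
Since $\DD$ is elliptic in the interior,
\begin{equation}\label{interior}
[\nabla u]_z\lesssim\delta(z)^{-1}\osc_{B(z,\delta(z)/2)}u
+\sup_{B(z,\delta(z)/2)}(|v|+|h|+|u|).
\end{equation}

Suppose there is a sequence with $M=1$ and $\|v\|_\infty\to0$. By
Proposition \ref{Papriori} with $\beta=0$,
\begin{equation}\label{bloch}
|\nabla h|\le o(1)\,\delta^{-1},\qquad|h|\le o(1)\log(2+1/\delta).
\end{equation}
Also $\|u\|_2\to0$ while $\|u\|_{C^{1/2}}\lesssim1$, so
$\|u\|_{C^{1/4}}\to0$. By \eqref{interior},
\begin{equation}\label{low}
[\nabla u]_z\le o(1)\,\delta(z)^{-3/4}.
\end{equation}
Choose $z_\nu$ with $\delta(z_\nu)^{1/2}[\nabla u]_{z_\nu}\ge1/2$. By
\eqref{low}, $t=\delta(z_\nu)\to0$. Scale at $z_\nu$.

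\smallskip\noindent
\emph{Step 1. The normal part.} Let $y$ be the contraction of $u$ with
$\db r$, written in the standard coordinates. Thus $y=bu$ for a uniformly
Lipschitz matrix $b$, and $y=0$ on $\partial D$. As $h$ is a holomorphic
function, $\DD^2u=\DD v$. The operator $-\DD^2$ is a scalar operator
$\dv(a\nabla\,\cdot)$ plus terms of lower order. We have
\[
\dv(a\nabla y)=\dv\bigl((a\nabla b)u\bigr)+a\nabla b\cdot\nabla u
+b\dv(a\nabla u),
\]
and $b\,\DD v$ is of the form $\dv(O(|v|))+O(|v|)$. It follows that
\[
\dv(a\nabla y)=\dv F+E,\qquad|F|\lesssim|u|+|v|,\qquad
|E|\lesssim|\nabla u|+|u|+|v| .
\]
By \eqref{low},
\[
\int_{D\cap B(x,s)}|E|\le o(1)\,s^{2n-3/4}\qquad(x\in\C^n,\ s>0).
\]
For balls small compared with their distance to $\partial D$ this is
H\"older's inequality. For the others it follows by summing over Whitney
balls. Hence the gradient of the Newtonian potential of $1_DE$ is $o(1)$
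in $L^\infty$. So $E$ can be absorbed into $\dv F$, and \eqref{bmo} shows
that $\nabla y=o(1)$ in $L^2\cap BMO(D)$.

In the frame near $p_\nu$, the form $u''$ is a Lipschitz matrix times $y$.
Let $Y$ be one of the fields $L_j$, $\bar L_j$, $j\le n$, and let $B$ be a
ball of radius $\simeq t$ centred in $D$ near $p_\nu$. By the
John--Nirenberg inequality there is a constant $c_B$ such that, uniformly
in $B$,
\begin{equation}\label{normal}
|c_B|\lesssim\log(1/t),\qquad
\frac1{|D\cap B|}\int_{D\cap B}|Yu''-c_B|^p=o(1).
\end{equation}

\smallskip\noindent
\emph{Step 2. The tangential part.} Let $Q=Q_1\times Q_2\subset U_\psi$ be
the product of a closed ball and a closed disc. Norms on $Q$ are taken in
the variables $(Z,W)$. Each estimate below holds for every such $Q$, so we
may enlarge $Q$ slightly when we apply an interior estimate.

Cut $Q_1$ into pieces of diameter $\simeq\sqrt t$. The product of a piece
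with $Q_2$ corresponds to a set in $D$ of diameter $\simeq t$, at distance
$\simeq t$ from $\partial D$. Applying \eqref{frame}, \eqref{bloch} and
\eqref{normal} on each of these sets, we get
\begin{equation}\label{tang}
\DD_bu'=c_\nu(Z)+o(1),\qquad\bar L_nu'=O(\log(1/t))\qquad\text{in }L^p(Q).
\end{equation}
Here $c_\nu$ is independent of $W$ and $|c_\nu|\lesssim\log(1/t)$.

Put $\Phi=t^{-1/2}u'$, so that
\[
\nabla_Z\Phi=\nabla_{z'}u',\qquad\nabla_W\Phi=t^{1/2}\nabla_wu'.
\]
Since $M=1$, both $\nabla_W\Phi$ and $\sqrt t\,\nabla_Z\Phi$ are bounded
in $L^p(Q)$. From \eqref{fields} and \eqref{tang},
\begin{equation}\label{flat}
\partial_{\bar W}\Phi=o(1),\qquad\DD_0\Phi=c_\nu(Z)+O(1)\qquad
\text{in }L^p(Q).
\end{equation}
The H\"older bound on $u$ shows that $\osc_Q\Phi\lesssim t^{-1/4}$. Apply
the interior $L^p$ estimate for $\DD_0$ on each slice $W=\text{const}$,
and integrate in $W$. The result is
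\begin{equation}\label{horiz}
\|\nabla_Z\Phi\|_{L^p(Q)}\lesssim t^{-1/4}.
\end{equation}
In particular $\sqrt t\,\nabla_Z\Phi\to0$, and \eqref{fields} now gives
the sharper equation
\begin{equation}\label{limit}
\DD_\psi\Phi=c_\nu(Z)+o(1)\qquad\text{in }L^p(Q).
\end{equation}

\smallskip\noindent
\emph{Step 3. The limit.} Let $G$ be a weak limit of $\partial_W\Phi$ in
$L^p_{loc}(U_\psi)$. Differentiating \eqref{flat} and \eqref{limit} in
$W$, we find $\partial_{\bar W}G=0$ and $\DD_\psi G=0$.

If $Q_1$ is small and $Q_2$ has radius a small fixed multiple of $\rho$,
then $M=1$ implies that the $L^p$ mean of $G$ over $Q$ is
$\lesssim\rho^{-1/2}$. Letting $Q_1$ shrink and using the mean value
property in $W$, we get $|G|\lesssim\rho^{-1/2}$ almost everywhere.

Next, $u_0\perp A^2(D)$, so $(B_1u_0,\Theta_\nu)=0$ for the functions of
Lemma \ref{transplant}. We have $[B_1u_0]_z\lesssim\delta(z)^{1/2}$ on
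$D$. By \eqref{fields}, $t^{-1/2}B_1u_0$ converges to $-2\rho G_0$ weakly
in $L^p_{loc}(U_\psi)$. As in the proof of Proposition \ref{Papriori}, it
follows that $G$ satisfies \eqref{orth} with $m=1$. By Theorem
\ref{liouville}, $G=0$.

\smallskip\noindent
\emph{Step 4. The contradiction.} Choose $Q$ so that it contains the
rescaled balls $B(z_\nu,t/2)$. On these balls $|Z|\lesssim\sqrt t$. Let
\[
\Psi(Z,W)=\Phi(Z,W)-\frac1{|Q_2|}\int_{Q_2}\Phi(Z,\cdot).
\]
The H\"older bound on $u$ shows that $\Psi$ is bounded. The term
$c_\nu(Z)$ cancels in $\DD_0\Psi$, which is therefore bounded in $L^p(Q)$
by \eqref{flat}. Hence $\Psi$ is bounded in $W^{1,p}(Q)$, and a
subsequence converges uniformly. The limit has mean zero in $W$, and it is
independent of $W$ because $G=0$ and $\partial_{\bar W}\Phi\to0$. Thus
$\Psi\to0$ uniformly on $Q$.

By \eqref{horiz} and Morrey's inequality, for $|Z|\lesssim\sqrt t$ we have
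\[
|\Phi(Z,W)-\Phi(0,W)|\lesssim t^{-1/4}\,t^{\frac12(1-2n/p)}=t^{1/8}.
\]
So the oscillation of $u'$ on $B(z_\nu,t/2)$ is $o(t^{1/2})$. That of
$u''$ is $O(t\log(1/t))$ by \eqref{normal}, and that of the frame is
$O(t)$. Now \eqref{interior} and \eqref{bloch} give
$t^{1/2}[\nabla u]_{z_\nu}\to0$, contrary to the choice of $z_\nu$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{neumann} and \ref{bergman}]
Exhaust $D$ by the smooth admissible domains $D_j$, with operators $P_j$
and $S_j$. Let $v_j\in C^\infty(\overline D_j)$ converge to $v$ in
$L^2(D)$, all forms being extended by zero.

A weak limit $h$ of $P_jv_{j,0}$ is holomorphic. Moreover
$v_0-h\perp A^2(D)$, since elements of $A^2(D)$ restrict to $D_j$. So
$h=Pv_0$. Next, the forms $u_j=S_jv_j$, $\db u_j$ and $\db^*u_j$ are
bounded in $L^2$. Let $u$, $a$ and $b$ be weak limits. Then $\db u=a$.
Every $g\in\Dom(\db)$ restricts to $D_j$, so $(u,\db g)=(b,g)$. Thus
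$u\in\Dom(\DD)$ and $u$ satisfies \eqref{defS}, that is, $u=Sv$.

If $v$ is bounded, we can take $\|v_j\|_\infty\le\|v\|_\infty$. Then
Proposition \ref{Sapriori} shows that $S:L^\infty\to C^{1/2}$. Since $S$
is self-adjoint, it is bounded on $L^p$ for $1\le p\le\infty$. This proves
Theorem \ref{neumann}.

If $v\in C^\beta$, take for $v_j$ the mollifications of an extension of
$v$. Proposition \ref{Papriori} and the Hardy--Littlewood lemma give
$\|Pv\|_{C^\beta}\lesssim\|v\|_{C^\beta}$.

Finally, for $m=0$ Proposition \ref{Papriori} says that
\[
\int_{D_j}|K_j(z,\zeta)|\,\delta_j(\zeta)^\beta\,dV(\zeta)\lesssim
\delta_j(z)^\beta,\qquad-1<\beta<0 .
\]
Applying the convergence of $P_j$ to bump functions shows that $K_j\to K$
pointwise. By Fatou's lemma the same inequality holds for $K$ on $D$.
Schur's test with a small negative power of $\delta$ gives the $L^p$
bounds.
\end{proof}

To localize we need a gain of integrability.

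\begin{lemma}\label{gain}
Let $D$ be admissible and $p_0=8n+4$. Then $S:L^a\to L^b$ is bounded
whenever $1\le a\le b\le\infty$ and $1/a-1/b\le1/p_0$.
\end{lemma}

\begin{proof}
Let $\|v\|_{p_0}=1$ and $0<s<1$. Split $v$ according to whether
$|v|>s^{-1/4}$. The large part has $L^2$ norm at most $s^{n+1/4}$. Apply
the $L^2$ bound for $S$ to this part, and the H\"older bound to the other.
This shows that the mean oscillation of $Sv$ over $D\cap B(z,s)$ is
$O(s^{1/4})$ for every $z\in D$. Summing over dyadic $s$ gives
$S:L^{p_0}\to L^\infty$. The rest follows by duality and interpolation.
\end{proof}

\section{$C^k$ estimates}\label{ck}

\begin{lemma}\label{local}
Let $r\in C^{k+1,1}(B(0,1))$ satisfy $r(0)=0$ and $|\nabla r(0)|\ge1/A$.
Suppose that $r$ and the metric satisfy the bounds on derivatives and on
the complex Hessian in the definition of admissibility. Put
$D=\{r<0\}\cap B(0,1)$. Let $f$ be a $(0,q)$-form, $q\ge1$, such that
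$\chi f\in\Dom(\DD)$ for all $\chi\in C_c^\infty(B(0,1))$. Then, for some
$\eta>0$ depending only on $n$, $k$ and $A$,
\[
\|f\|_{C^{k+1/2}(D\cap B(0,\eta))}\lesssim
\sum_{j\le k}\|\nabla^j\DD f\|_{L^\infty(D)}+\|f\|_{L^2(D)}.
\]
\end{lemma}

\begin{proof}
We may assume that the right side is $1$. The estimates below hold on
neighborhoods of $0$ which shrink a finite number of times.

Let $k=0$. For small $s$ the sphere $|z|=s$ is nearly orthogonal to
$\{r=0\}$. A regularized maximum of $r$ and $|z|^2-s^2$ therefore defines
an admissible domain $D'\subset D$, which agrees with $D$ in $B(0,s/2)$.
If $\chi$ is supported in that ball, then $\chi f$ has no component of
degree $0$, and so
\[
\chi f=S_{D'}\bigl(\chi\DD f+[\DD,\chi]f\bigr).
\]
The commutator has order zero. Finitely many applications of Lemma
\ref{gain} show that $f$ is bounded near $0$. One more application of this
identity, with the H\"older bound for $S_{D'}$, gives $f\in C^{1/2}$.

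Let $k\ge1$. Use $C^{k+1,1}$ coordinates $(x,s)$ with $s=-r$ and
$x\in\mathbb R^{2n-1}$, and express forms in the frame of Section
\ref{adm}. After multiplication by the inverse of the symbol of $\DD$ in
the direction $ds$, the equation for $f$ becomes
\begin{equation}\label{system}
\mathscr Lf:=\partial_sf+\sum_ia_i\partial_{x_i}f+a_0f=v .
\end{equation}
Here $a_i\in C^{k,1}$, $a_0\in C^{k-1,1}$, and $v$ has bounded derivatives
up to order $k$. The form $f$ is continuous, and $f''=0$ on $s=0$.
Convolution in $x$ preserves this boundary condition. So the case $k=0$
applies to such convolutions of $f$.

Suppose that $f$ is of class $C^\sigma$ in $x$, uniformly in $s$, for some
$\sigma<k$ with $2\sigma\notin\mathbb Z$. Let
$\kappa\in C_c^\infty(\mathbb R^{2n-1})$ have vanishing moments up to
order $k$, and put $\kappa_\varepsilon=\varepsilon^{1-2n}\kappa(\cdot/\varepsilon)$.
The convolutions of $\kappa_\varepsilon$ with $f$, $v$ and $a_0f$ are
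$O(\varepsilon^\sigma)$. So is the commutator
\[
\int\bigl(a_i(x)-a_i(y)\bigr)\kappa_\varepsilon(x-y)\,\partial_{y_i}f(y)\,dy .
\]
To see this, write $f$ as its Taylor polynomial at $x$ plus a remainder
$O(|x-y|^\sigma)$. The remainder contributes $O(\varepsilon^\sigma)$ after
an integration by parts. The polynomial contributes $O(\varepsilon^{k+1})$,
because $a_i\in C^{k,1}$.

Hence $\mathscr L(\kappa_\varepsilon*f)=O(\varepsilon^\sigma)$, and the
case $k=0$ gives
$\|\kappa_\varepsilon*f\|_{C^{1/2}}\lesssim\varepsilon^\sigma$. It follows
that $\kappa_\varepsilon*\kappa_\varepsilon*f=O(\varepsilon^{\sigma+1/2})$
for every such $\kappa$. By the characterization of H\"older spaces
through local means, $f$ is of class $C^{\sigma+1/2}$ in $x$.

Starting from $\sigma=3/8$, we reach $k+3/8$ in $2k$ steps. Then
\eqref{system} shows, by induction on the number of $s$-derivatives, that
all derivatives of $f$ of order $\le k$ are bounded. For $|\alpha|=k$ the
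form $\mathscr L\partial_x^\alpha f$ is therefore bounded, and so is
$\mathscr L$ applied to the mollifications of $\partial^\alpha_xf$ in $x$,
uniformly. The case $k=0$ gives $\partial_x^\alpha f\in C^{1/2}$. A last
use of \eqref{system} gives the same for the remaining derivatives of
order $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The forms $\db f$ and $\db^*f$ have different degrees, so their norms are
equivalent to that of $\DD f$. Part i) follows from Lemma \ref{local},
interior elliptic estimates, and a finite covering by coordinate balls.

For ii), let $Q_k(f)$ denote the right side. Fix $z\in D$ with
$\gamma(z)>0$ and put $\lambda=c\gamma(z)$, with $c$ a small constant.
Since $\gamma$ is Lipschitz, $\gamma\simeq\lambda$ on $B(z,2\lambda)$.

Suppose that there is a point $p\in\partial D$ with $|z-p|<\eta\lambda/2$.
The function $\lambda^{-2}r(p+\lambda\,\cdot)$ and the rescaled metric
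satisfy the hypotheses of Lemma \ref{local}, with $A$ independent of $z$.
If there is no such point, we use the interior estimate on
$B(z,\eta\lambda/2)$ instead. In both cases the rescaled form has $L^2$
norm $\lesssim\lambda^{-n}\|f\|_2$, and the $j$-th derivatives of its data
are $\lambda^{j+1}\nabla^j\DD f$. Thus, for $x,y\in D\cap B(z,\eta\lambda/4)$
and $j\le k$,
\[
|\nabla^jf(x)|\lesssim\lambda^{-n-j}Q_k(f),\qquad
\frac{|\nabla^jf(x)-\nabla^jf(y)|}{|x-y|^{1/2}}\lesssim
\lambda^{-n-j-1/2}Q_k(f).
\]

Let $N=n+k+1/2$. We have $|\nabla^j\gamma^N|\lesssim\gamma^{N-j}$ for
$j\le k+1$. Hence $|\nabla^j(\gamma^Nf)|\lesssim\gamma^{k-j+1/2}Q_k(f)$
for $j\le k$. Moreover the H\"older quotients of $\nabla^k(\gamma^Nf)$ are
$\lesssim Q_k(f)$ for pairs of points in one of the above balls. For any
other pair, $\gamma(x)+\gamma(y)\lesssim|x-y|$, and the pointwise bound
suffices.
\end{proof}

We conclude with the estimate for the canonical solution in all degrees.

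\begin{cor}
Let $D\subset\subset\C^n$ be strictly pseudoconvex with $C^{k+1,1}$
boundary, $k\ge0$. Let $f$ be a $\db$-closed $(0,q)$-form, $q\ge1$. Then
the canonical solution $u=\db^*N_qf$ of $\db u=f$ satisfies
\[
\|u\|_{C^{k+1/2}}\lesssim\|f\|_{C^k},
\]
where for $k=0$ it is enough that $f$ be bounded.
\end{cor}

\begin{proof}
For $k=0$ this is contained in Theorem \ref{neumann}. For $q\ge2$ apply
Theorem \ref{main} i) to $u$, using $\db^*u=0$ and
$\|u\|_2\lesssim\|f\|_2$.

Let $q=1$ and $k\ge1$. By \cite{SY}, on a bounded strictly pseudoconvex
domain with $C^2$ boundary, $\db$ has a solution operator that is bounded
from the H\"older--Zygmund space of order $s$ to that of order $s+1/2$,
for every $s>0$. So there is a solution $v$ with
$\|v\|_{C^{k+1/2}}\lesssim\|f\|_{C^k}$. Then $u=v-Pv$, and Theorem
\ref{bergman} applies with $\beta=k+1/2$.
\end{proof}

\end{document}
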